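\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\pa}{\partial}
\newcommand{\CI}{C^\infty}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O_2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Box}{\square}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
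\numberwithin{equation}{section}

\begin{document}
\title{Sharp diffraction estimates for conormal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Lorentzian metric with a conormal singularity of H\"older order $\alpha$ at a time-like submanifold, we prove that the reflected wave has $\alpha$ more Sobolev derivatives than the incident wave. This holds for every $\alpha>0$, in every codimension and at every Sobolev order, and the gain is optimal. Consequently each reflection in the multiple scattering series gains $\alpha$ derivatives, with no limiting regularity.
\end{abstract}

\maketitle

\section{Introduction}
Suppose that a metric is singular like the $\alpha$th power of the distance to a submanifold $Y$. A wave that strikes $Y$ is mostly transmitted, but part of it is reflected or, in higher codimension, diffracted into a cone of directions. We determine how regular that part is. Informally, if the incident wave lies in $H^r$, then the reflected wave lies in $H^{r+\alpha}$, and in general in no better Sobolev space. This is true for all $\alpha>0$, all $r\in\RR$ and all codimensions.

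The problem was studied by de Hoop, Uhlmann and Vasy \cite{DHUV}. For a hypersurface and $\alpha>1$ they obtained any gain $\ep_0<(\alpha-1)/2$, provided the final Sobolev order $s$ satisfies $\ep_0\le s<\alpha-\ep_0-1/2$. In higher codimension they proved a version in which the background regularity is not microlocalized. For coefficients with no conormal structure there are the results of Bony \cite{Bony81}, Taylor \cite{Taylor} and Smith \cite{Smith}, and recently of Rozendaal \cite{Rozendaal}, who obtains a gain of $\alpha-1$ for $\alpha>1$ and a bounded range of $s$.

The work closest to ours is that of Gannot and Wunsch \cite{GW} on semiclassical Schr\"odinger operators with a smooth metric and a potential conormal to a hypersurface. They prove the gain $\alpha$, and propagation at glancing points, when $\alpha>1$, and they suggest that the gain may persist for all $\alpha>0$. At lower regularity, Galkowski and Wunsch \cite{GaW} showed that defect measures are not reflected at transversal incidence, without a rate. Demanet and Lafitte \cite{DL} studied the reflection coefficient of a flat fractional interface, and Wunsch, Yang and Zou \cite{WYZ} proved a trace formula for conormal potentials.

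We now fix notation. Let $X$ be a $\CI$ manifold of dimension $n$, and $Y$ a closed embedded submanifold of codimension $k\ge1$. We use adapted coordinates $z=(x,y)\in\RR^k\times\RR^{n-k}$, in which $Y=\{x=0\}$, with dual coordinates $\zeta=(\xi,\eta)$. As in \cite{DHUV}, $I^{[-s_0]}(Y)$ consists of the distributions that are locally, modulo $\CI$, of the form $\int e^{ix\cdot\xi}a(y,\xi)\,d\xi$ with $a\in S^{-s_0}$. Throughout, $g$ is a Lorentzian metric with
$$
g\in I^{[-s_0]}(Y),\qquad \alpha=s_0-k>0,
$$
and $Y$ is time-like, so the dual metric $G$ is definite on $N^*Y$. In a chart we put
$$
P=|\det g|^{1/2}\Box=\sum_{i,j}D_i\kappa_{ij}D_j,\qquad \kappa_{ij}=|\det g|^{1/2}G^{ij},\qquad p=\sum_{i,j}\kappa_{ij}\zeta_i\zeta_j .
$$
The equation $\Box u=0$ means $Pu=0$.

Let $\Sigma=\{p=0\}\subset T^*X\setminus o$. Two points of $\Sigma\cap T^*_YX$ are \emph{related} if they have the same $(y,\eta)$. Such a point is \emph{transversal} if $\pa_\xi p\neq0$ there, and \emph{glancing} otherwise; $\cG$ is the set of glancing points. The points related to a transversal point form an ellipsoid of transversal points, while a glancing point is related only to itself.

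For $\alpha>1$, a \emph{bicharacteristic} is an integral curve in $\Sigma$ of the continuous vector field $H_p$. For $\alpha\le1$ the derivative $\pa_xp$ need not exist on $Y$. A bicharacteristic is then a continuous curve in $\Sigma$ that satisfies Hamilton's equations for $x,y,\eta$ at all times, and the equation for $\xi$ whenever $x\ne0$. We show in Section~\ref{sec:bichar} that through a transversal point there is a locally unique bicharacteristic $\gamma$. Its short segments $\gamma((-t_0,0))$ and $\gamma((0,t_0))$ are the \emph{incoming} and \emph{outgoing rays} at $\gamma(0)$.

Some regularity in $x$ is needed for $Pu$ to be defined. Let $H^{m,l}$ be the space of $v$ with $\la\zeta\ra^m\la\eta\ra^l\hat v\in L^2$. We call $u$ \emph{$s$-admissible} if $Pu\in H^{s-1}_\loc(X\setminus Y)$ and each point of $Y$ has an adapted chart in which
\begin{equation}\label{eq:admissible}
u\in H^{m,l}_\loc,\quad Pu\in H^{m-2,s+1-m}_\loc\quad\text{for some } l\in\RR,\ \ 1-\alpha-\tfrac k2<m\le1.
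\end{equation}
Solutions of $\Box u=0$ in $H^{1,l}_\loc$ are admissible for all $s$, however negative $l$ is. By Lemma~\ref{lemma:mult}, $u$ is also $s$-admissible if $u\in H^m_\loc$ and $\Box u\in H^{s-1}_\loc$ with $m,s>1-\alpha-k/2$. This includes all the distributions in Theorems~1.1 and~1.4 of \cite{DHUV}.

\begin{thm}\label{thm:main}
Let $\alpha>0$, $k\ge1$ and $s\in\RR$. Let $u$ be $s$-admissible and let $q_0$ be a transversal point. Suppose that $\WF^{s-\alpha}(u)$ misses the incoming ray at every point related to $q_0$, and that $\WF^s(u)$ misses the incoming ray at $q_0$. Then $\WF^s(u)$ misses $q_0$ and the outgoing ray at $q_0$.
\end{thm}

In particular the background regularity can be microlocalized in every codimension, as was anticipated in \cite[Remark~1.2]{DHUV}. At glancing points no background regularity is needed.

\begin{thm}\label{thm:global}
Let $\alpha>0$, $k\geq 1$ and $s\in\RR$, and let $u$ be $s$-admissible.
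\begin{enumerate}
\item Every glancing point of $\WF^s(u)$ is an interior point of a bicharacteristic contained in $\WF^s(u)$.
\item If $\WF^{s-\alpha}(u)$ contains no transversal point, for instance if $u\in H^{s-\alpha}_\loc$, then $\WF^s(u)\cap\Sigma$ is a union of maximally extended bicharacteristics.
\end{enumerate}
\end{thm}

Together the two theorems describe multiple scattering: a wave that has been reflected $j$ times has gained $j\alpha$ derivatives.

\begin{cor}\label{cor:multiple}
Let $u$ be $s$-admissible and $q\in\WF^s(u)\cap\Sigma$. There is a finite or infinite sequence of backward bicharacteristic segments
$$
\gamma_j\subset\WF^{s-j\alpha}(u),\qquad j=0,1,\dots,
$$
such that $\gamma_0$ starts at $q$ (and may be a single point), and $\gamma_{j+1}$ starts at a point related to, but different from, the end of $\gamma_j$. The last segment, if there is one, is maximally extended. Only finitely many segments pass over any compact subset of $X$.
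\end{cor}

Finally, the gain is optimal for every $\alpha$, every $k$ and every Sobolev order.

\begin{thm}\label{thm:sharp}
Let $\alpha>0$, $k\ge1$ and $n\ge\max(3,k+1)$. There is a static metric $g\in I^{[-k-\alpha]}(Y)$ on $\RR^n$, with $Y$ time-like of codimension $k$, that has the following property. For each $r\in\RR$ there are an admissible solution of $\Box u=0$ and a transversal point $q_0$ such that $\WF^r(u)$ misses the incoming rays at all points related to $q_0$, $\WF(u)$ misses the incoming ray at $q_0$, and the outgoing ray at $q_0$ lies in $\WF^\sigma(u)$ for every $\sigma>r+\alpha$.
\end{thm}

\begin{rem}
Theorem~\ref{thm:global} concerns only $\Sigma$, because for large $s$ a solution inherits singularities in $N^*Y$ from the coefficients. In the range of \cite[Theorem~1.4]{DHUV} the elliptic estimates of that paper give $\WF^s(u)\subset\Sigma$, so for time-like $Y$ we recover that theorem. Bicharacteristics through $\cG$ need not be unique, and for $\alpha\le1$ the definition lets them glide along $Y$. We do not determine which of them carry the singularity.
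\end{rem}

The proof is a positive commutator argument, and it does not use paired Lagrangian distributions. We take from \cite{GW} two ideas: splitting the coefficients by frequency, and measuring $u$ in a mixed norm $L^\infty L^2$. To reach $\alpha\le1$ we use a commutant whose derivative is as singular as $H_p$. To reach $k>1$ we let the direction of the mixed norm depend on the ray. The only property of the signature that we use is that $p$ is definite on $N^*Y$. We may therefore replace $P$ by $-P$, which reverses the bicharacteristics.

Section~\ref{sec:structure} describes the commutant, and Section~\ref{sec:bichar} the bicharacteristics. In Section~\ref{sec:spaces} we reduce \eqref{eq:admissible} to the case $m=1$, and in Section~\ref{sec:smoothing} we set up the calculus. Sections~\ref{sec:elliptic} and~\ref{sec:prop-est} contain the elliptic and propagation estimates. Theorems~\ref{thm:main} and~\ref{thm:global} and the corollary are proved in Section~\ref{sec:prop-sing}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}.

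\section{The structure of the commutator argument}\label{sec:structure}
Our propagation estimates all say that if $u$ is regular on one side of a hypersurface through $q$ transversal to $H_p$, then $u$ is regular at $q$. Such a statement is local at $q$. It can therefore be proved by raising the Sobolev order in small steps, with a new neighborhood of $q$ at each step.

The commutant is a variant of those of H\"ormander \cite{Hor71} and Melrose and Sj\"ostrand \cite{MS}. Let $\phi_0$ be real with $\phi_0(q)=0$, and let $\omega$ be the square of the Euclidean distance to $q$. Given $\ep>0$, take a real $\psi\in\CI_c(\{\omega<\ep^2\})$ equal to $1$ on $\{\omega\le\ep^2/2\}$. Let $\chi_0(t)=e^{1/t}$ for $t<0$ and $\chi_0(t)=0$ for $t\ge0$. Then $\chi_1=(-\chi_0')^{1/2}$ is smooth. Put
\begin{equation}\label{eq:commutant}
\phi=\phi_0+\omega-\ep^2/4,\qquad a=\chi_0(\phi)\psi^2,\qquad b_0=\chi_1(\phi)\psi .
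\end{equation}
Both $a$ and $b_0$ are positive at $q$, and
\begin{equation}\label{eq:da}
a=\phi^2b_0^2,\qquad da=-b_0^2\,d\phi+\chi_0(\phi)\,d(\psi^2).
\end{equation}
The last term is supported in the compact set
\begin{equation}\label{eq:control}
K_\ep=\{\omega\le\ep^2,\ \phi_0\le-\ep^2/4\},
\end{equation}
on which $u$ will be regular by hypothesis.

Here is the heuristic behind the exponent $\alpha$. Consider a wave of frequency $1/h$ along which the coordinate $x_1$ increases. Only the part of $\kappa_{ij}$ at frequencies $\gtrsim1/h$ can change its direction abruptly. That part has size $h^\alpha$ and is concentrated in $|x|\lesssim h$. Propagation loses one power of $h$, so an $L^2$ estimate gives the gain $\alpha-1$. Estimating $u$ in $L^\infty_{x_1}L^2$ and the source in $L^1_{x_1}L^2$ recovers the width $h$ of the region, and gives $\alpha$. The low frequencies of $\kappa_{ij}$ contribute a term of size $|x|^{\alpha-1}$ to $H_p$. This is unbounded if $\alpha<1$, but it is integrable in $x_1$, and we dominate it by taking for $\phi_0$ a primitive of a majorant.

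\section{Bicharacteristics}\label{sec:bichar}
Let $f\in I^{[-k-\alpha]}(Y)$ have compact support in a chart. Write $f=\sum_{\nu\ge0}f_\nu$ for its Littlewood--Paley decomposition in $x$. We use real even multipliers, with $f_\nu$ having spectrum in $|\xi|\le2^{\nu+1}$. The symbol estimates for $f$ are equivalent to
\begin{equation}\label{eq:dyadic}
|\pa_x^\beta\pa_y^{\beta'} f_\nu|\le C_{\beta\beta' N}\,2^{\nu(|\beta|-\alpha)}\la2^\nu x\ra^{-N}\quad\text{for all }\beta,\beta',N.
\end{equation}
These in turn say that $f$ remains in the Zygmund space $C^\alpha_*$ under any number of vector fields tangent to $Y$. Since $C_*^\alpha$ is closed under products and composition with smooth functions, so is $I^{[-k-\alpha]}(Y)$. Hence $\kappa_{ij}\in I^{[-k-\alpha]}(Y)$.

Fix $0<\theta<\min(\alpha,1)$. By \eqref{eq:dyadic}, all $y$-derivatives of $\kappa_{ij}$ are continuous, and locally
\begin{equation}\label{eq:pointwise}
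|\pa_z^\beta\kappa_{ij}|\le C_\beta|x|^{\theta-|\beta|},\qquad|\beta|\ge1 .
\end{equation}
In particular $x_i\pa_{x_j}p$ is continuous and vanishes on $Y$. So the functions $x_i\xi_j$ also obey Hamilton's equations along a bicharacteristic at all times. It follows that, up to parametrization, the definition of a bicharacteristic does not depend on the adapted chart.

For hypersurfaces, versions of the next lemma appear in \cite{DHUV,GW,GaW}.

\begin{lemma}\label{lemma:bichar}
Bicharacteristics in $\Sigma\setminus\cG$ are determined by any one of their points. For each compact $K\subset\Sigma\setminus\cG$ there is $t_0>0$ such that the bicharacteristics with $\gamma(0)\in K$ exist on $[-t_0,t_0]$ and form a compact family for uniform convergence.
\end{lemma}

\begin{proof}
It suffices to work near a transversal point, where, say, $\pa_{\xi_1}p\ne0$. Write $z=(x_1,z')$ and use $x_1$ as the parameter. Hamilton's equations become $dz'/dx_1=F_1$, $d\zeta/dx_1=F_2$. The $F_i$ are smooth for $x_1\ne0$, and \eqref{eq:pointwise} gives
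\begin{gather*}
|F_1|+|\pa_\zeta F_1|\le C,\qquad|\pa_{z'}F_1|+|F_2|+|\pa_\zeta F_2|\le C|x_1|^{\theta-1},\\
|\pa_{z'}F_2|\le C|x_1|^{\theta-2}.
\end{gather*}
Since $|x_1|^{\theta-1}$ is integrable, Carath\'eodory's theorem gives solutions on a uniform interval. They are uniformly H\"older continuous, and limits of solutions are solutions by dominated convergence. Along a solution $p$ is continuous, and locally constant for $x_1\ne0$, hence constant.

Uniqueness can fail only at $x_1=0$. Let $\Delta z'$, $\Delta\zeta$ be the differences of two solutions that agree there. Put
$$
M(t)=\sup_{0<|x_1|\le t}\big(|\Delta\zeta|+|\Delta z'|/|x_1|\big),
$$
which is finite because $F_1$ is bounded. For $|x_1|\le t$ the second equation gives $|\Delta\zeta|\le Ct^\theta M(t)$. The first then gives $|\Delta z'|\le C|x_1|t^\theta M(t)$. Hence $M(t)=0$ for small $t$.
\end{proof}

\section{Tangential Sobolev spaces}\label{sec:spaces}
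Note that $H^{m,l}\subset H^{m',l'}$ if $m\ge m'$ and $m+l\ge m'+l'$. Where $\eta\neq0$, the elements of $H^{m,l}$ are microlocally in $H^{m+l}$. Near $Y$ we have $\eta\ne0$ on $\Sigma$.

\begin{lemma}\label{lemma:mult}
Let $f\in I^{[-k-\alpha]}(Y)$ have compact support. If $|\sigma|<\alpha+k/2$ and $l\in\RR$, then multiplication by $f$ is bounded on $H^{\sigma,l}$, with norm bounded by a seminorm of $f$.
\end{lemma}

\begin{proof}
By duality we may take $\sigma\ge0$. We have $|\hat f(\zeta)|\le C_N\la\xi\ra^{-k-\alpha}\la\eta\ra^{-N}$, and must bound on $L^2$ the operator with kernel
$$
\hat f(\zeta-\zeta')\,(\la\zeta\ra/\la\zeta'\ra)^\sigma(\la\eta\ra/\la\eta'\ra)^l .
$$
The decay in $\eta-\eta'$ absorbs the last factor. Where $\la\zeta\ra\le2\la\zeta'\ra$, the kernel is dominated by an integrable function of $\zeta-\zeta'$. Elsewhere $\la\zeta\ra\le2|\zeta-\zeta'|$ and the kernel increases with $\sigma$, so we may assume $k/2<\sigma<\alpha+k/2$. The kernel is then at most
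$$
C\la\xi-\xi'\ra^{\sigma-k-\alpha}\la\xi'\ra^{-\sigma}\la\eta-\eta'\ra^{-n}.
$$
This is a Hilbert--Schmidt kernel in $(\xi,\xi')$ times an integrable function of $\eta-\eta'$.
\end{proof}

\begin{lemma}\label{lemma:reduction}
Let $u$ be $s$-admissible. To study the sets $\WF^r(u)\cap\Sigma$, $r\le s$, near a point of $Y$, we may assume the following. The point is $0\in X=\RR^n$, the functions $\kappa_{ij}-\kappa_{ij}(0)$ have compact support, and $|p(z,\xi,0)|\ge c|\xi|^2$. Moreover $u$ has compact support, and for some $N$ and some neighborhood $\Omega$ of $0$,
\begin{equation}\label{eq:reduced}
u\in H^{1,-N},\qquad Pu=f_0+\sum_{j=1}^nD_jf_j,\qquad f_j\in H^{0,-N}\cap H^{0,s}_\loc(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
Dilate the coordinates and replace the coefficients by
$$
\kappa_{ij}(0)+\chi(z)\big(\kappa_{ij}(\lambda z)-\kappa_{ij}(0)\big),
$$
where $\chi\in\CI_c$ equals $1$ near $0$. The seminorms of the second term in $I^{[-k-\alpha]}(Y)$ are $O(\lambda^\theta)$ as $\lambda\to0$. Indeed, by \eqref{eq:dyadic} the dyadic pieces with $2^\nu\lambda\ge1$ contribute $O(\lambda^\alpha)$ in total, and each of the others contributes $O(2^{\nu(1-\alpha)}\lambda)$ in $\CI_c$.

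Choose the sign of $P$ so that $p>0$ on $N^*Y$, and choose $M$ with $p(0,\zeta)+M\la\eta\ra^2\ge c\la\zeta\ra^2$. Let $L=P+M\la D_y\ra^2$. By Lemma~\ref{lemma:mult}, for small $\lambda$ a single Neumann series inverts $L:H^{\sigma,l}\to H^{\sigma-2,l}$ for the finitely many pairs $(\sigma,l)$, $m\le\sigma\le1$, that occur below.

Let $f\in H^{m-2,s+1-m}$ equal $Pu$ near $0$. Put $S=M\la D_y\ra^2L^{-1}$, so that $PL^{-1}=1-S$ and $S:H^{\sigma-2,l}\to H^{\sigma,l-2}$. Let $J\geq0$ be the least integer with $m+2J\ge1$. Then
$$
u_1=\sum_{0\le j<J}L^{-1}S^jf\in H^{m,s+1-m},\qquad f-Pu_1=S^Jf\in H^{-1,s}.
$$
On $\Sigma$, $u_1$ is microlocally in $H^{s+1}$. So we may replace $u$ by $u-u_1$, and then $Pu\in H^{-1,s}$ near $0$.

Suppose that $u\in H^{\sigma,l}$ near $0$, with $m\le\sigma<1$. Let $\sigma'=\min(\sigma+1,1)$ and $l'=\min(l-2,s)$. For a cutoff $\chi$ of small support,
$$
L\chi u=\chi Pu+[P,\chi]u+M\la D_y\ra^2\chi u\in H^{\sigma'-2,l'},
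$$
so $\chi u\in H^{\sigma',l'}$. After finitely many steps $\sigma=1$. We finally cut off $u$, and use that the elements of $H^{-1,l}$ are the sums $f_0+\sum D_jf_j$ with $f_j\in H^{0,l}$.
\end{proof}

In Sections~\ref{sec:smoothing}--\ref{sec:prop-est} we make the assumptions of this lemma. All points and cutoffs in phase space lie over $\Omega$ and in $\{\eta\ne0\}$.

\section{Symbol smoothing}\label{sec:smoothing}
Choose $\mu\in(0,1)$ close to $1$, and then $\delta>0$, so that
\begin{equation}\label{eq:parameters}
2\delta\le1-\mu,\qquad\delta\le\mu(1+\alpha)-1,\qquad\text{and}\quad\delta\le\mu\alpha-1\ \text{ if }\alpha>1.
\end{equation}
Then $\delta<1/2$ and $\delta<\mu\alpha<\alpha$. For a small parameter $h>0$ put
$$
\rho=1+(h^{2\mu}+x_1^2)^{(\theta-1)/2}.
$$
Thus $1\le\rho\le Ch^{-\mu}$, and $\rho$ is bounded in $L^1_\loc(\RR_{x_1})$ uniformly in $h$.

Let $\mathsf m$ be a product of powers of $\rho$, $\la z\ra$, $\la\zeta\ra$ and $\la\eta\ra$. We write $a\in S(\mathsf m)$ if
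$$
|\pa_z^\beta\pa_\zeta^{\beta'} a|\le C_{\beta\beta'}h^{-\mu|\beta|}\mathsf m,
$$
and put $S_c(\mathsf m)=\bigcap_NS(\mathsf m\la z\ra^{-N}\la\zeta\ra^{-N})$. Let $\Op(a)=a^w(z,hD)$ be the Weyl quantization. The substitution $z=h^\mu Z$ turns these into the standard semiclassical classes with parameter $h^{1-\mu}$, and $\mathsf m$ into an order function, uniformly in $h$. So the composition formula, $L^2$-boundedness of $\Op S(1)$ and the microlocal parametrix construction all apply \cite[Chapter~4]{Zworski}. Each term of an expansion gains $h^{1-\mu}$.

We write $\Phi(h)=\cO(h^r)$ if $\int_0^{h_0}h^{-2r}|\Phi(h)|^2\,dh/h<\infty$ for some $h_0>0$. Norms without a subscript are $L^2$ norms. By the theorems of Plancherel and Fubini, $q\notin\WF^r(u)$ if and only if $\|\Op(b)u\|=\cO(h^r)$ for some $b\in\CI_c$ equal to $1$ near $q$. The same bound holds for every $b\in S(1)$ supported in a fixed compact set disjoint from $\WF^r(u)$.

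Let $\pi(x,y,\xi,\eta)=(x,y,\eta)$. A \emph{tangential} operator is the quantization of a $\CI_c$ function of $(x,y,\eta)$. It acts in $y$, with $x$ as a parameter. For tangential $T$, \eqref{eq:reduced} gives in the same way
\begin{equation}\label{eq:source}
\|Tf_j\|=\cO(h^s).
\end{equation}
We say that $T=1$ near a set if this is true of its symbol. Finally, with $z=(x_1,z')$, let
$$
\cX=L^\infty(\RR_{x_1};L^2_{z'}),\qquad\cY=L^1(\RR_{x_1};L^2_{z'}).
$$

\begin{lemma}\label{lemma:mapping}
The following hold uniformly in $h$.
\begin{enumerate}
\item $\Op S_c(1)$ is bounded on $\cX$ and on $\cY$. $\Op S_c(\rho^{1/2})$ is bounded $\cX\to L^2$ and $L^2\to\cY$. $\Op S_c(\rho)$ is bounded $\cX\to\cY$.
\item Let $b\in S(1)$ be supported in $\pi^{-1}(K)$, with $K$ compact, and let $T=1$ near $K$. Let $f$ be a function that is bounded together with all its $y$-derivatives. Then $\Op(b)f(1-T)$ is $O(h^\infty)$ from $H^{0,-N}$ to $L^2$, and also to $\cY$ if $b\in S_c(1)$.
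\end{enumerate}
\end{lemma}

\begin{proof}
Integration by parts in $\zeta$ bounds the kernel of an element of $\Op S_c(\rho^\nu)$ at $(z,\tilde z)$ by
$$
C\rho(x_1)^\nu\la x_1\ra^{-2}h^{-n}\la(z-\tilde z)/h\ra^{-n-1}.
$$
Part (1) follows from the inequalities of Young and H\"older. For (2), take $T'=1$ near $K$ such that $T=1$ near the support of its symbol. Then $\Op(b)(1-T')$ has symbol in $h^\infty S(\la\eta\ra^{-N})$, and in $h^\infty S_c(1)$ if $b\in S_c(1)$. The calculus in $y$ shows that $T'f(1-T)$ is $O(h^\infty)$ from $H^{0,-N}$ to $L^2$.
\end{proof}

We now apply symbol smoothing, in the sense of \cite{Taylor}, in the variables $x$. Dropping indices, write $\kappa=\kappa^\sharp+\kappa^\flat$, where $\kappa^\flat$ is the sum of the dyadic pieces of $\kappa-\kappa(0)$ with $2^\nu>h^{-\mu}$. By \eqref{eq:dyadic},
\begin{equation}\label{eq:flat}
|\pa_y^\beta\kappa^\flat|\le C_\beta h^{\mu\alpha}\la x/h^\mu\ra^{-2}.
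\end{equation}
For $|\beta|\ge1$ we also have
$$
|\pa_z^\beta\kappa^\sharp|\le Ch^{-\mu(|\beta|-1)}\sum_{2^\nu\le h^{-\mu}}2^{\nu(1-\theta)}\la2^\nu x\ra^{-2}\le Ch^{-\mu(|\beta|-1)}\rho .
$$
So $\kappa^\sharp\in S(1)$ and $\pa_z\kappa^\sharp\in S(\rho)$. If $\alpha>1$, then $\pa_z\kappa^\sharp\in S(1)$ and $\kappa^\sharp\to\kappa$ in $C^1$ as $h\to0$.

Put $P^\sharp=\sum hD_i\kappa^\sharp_{ij}hD_j$ and $p^\sharp=\sum\kappa^\sharp_{ij}\zeta_i\zeta_j$. The equation for $u$ becomes
\begin{equation}\label{eq:F}
F:=h^{-1}P^\sharp u=hf_0+\sum_jhD_jf_j-h^{-1}\sum_{i,j}hD_i\kappa^\flat_{ij}hD_ju .
\end{equation}

\begin{lemma}\label{lemma:commutator}
If $a\in S_c(1)$ and $\pa_za\in S_c(\rho)$, then
$$
\tfrac ih[P^\sharp,\Op(a)]-\Op(H_{p^\sharp}a)\in h^{1-\mu}\Op S_c(\rho).
$$
If $\alpha>1$, the same statement holds with $1$ in place of $\rho$.
\end{lemma}

\begin{proof}
The Weyl symbol of $P^\sharp$ is $p^\sharp+\frac{h^2}4\sum\pa_i\pa_j\kappa^\sharp_{ij}$, and the second term is in $h^{2-\mu}S(\rho)$. Consider the composition formula for $p^\sharp$ and $a$. The remainder after the first order term is $h^2$ times a sum of continuous bilinear expressions in the second derivatives of $p^\sharp$ and $a$. Each expression contains two $z$-derivatives in all. If both fall on the same factor, it lies in $h^{-\mu}S_c(\rho)$. Otherwise it lies in $S_c(\rho^2)\subset h^{-\mu}S_c(\rho)$.
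\end{proof}

\section{Elliptic estimates}\label{sec:elliptic}
Multiplication by $\kappa^\flat$ mixes all values of $\xi$. We therefore need estimates for $u$ on whole fibers of $\pi$, and in this section we deduce them from estimates on $\Sigma$. Put
$$
\nabla_hu=(u,hD_1u,\dots,hD_nu),\qquad w=h^{-1/2}\la x/h\ra^{-1},\qquad\Sigma_\varpi=\Sigma\cap\pi^{-1}(\varpi).
$$

\begin{Def}
We say that $u$ is \emph{$r$-regular} at $\varpi=(x,y,\eta)$ if $\|T\nabla_hu\|=\cO(h^r)$ for some tangential $T$ equal to $1$ near $\varpi$. It is \emph{$r$-regular with weight} at $\varpi$ if $\|wT\nabla_hu\|=\cO(h^r)$ for some such $T$. It is \emph{$r$-regular on slices} at $q=(z,\zeta)$ if $\|\Op(b)u\|_\cX=\cO(h^r)$ for some $b\in\CI_c$ equal to $1$ near $q$. In the last condition any one of the coordinates $\pm x_j$ may play the role of $x_1$, and the choice may depend on $q$.
\end{Def}

Each property holds when $r$ is sufficiently negative. By Lemma~\ref{lemma:mapping}, each estimate passes to cutoffs of smaller support, and $r$-regularity on slices at $q$ implies $q\notin\WF^r(u)$. The weight serves to compare different choices of $x_1$: for each of them,
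\begin{equation}\label{eq:wX}
\|wv\|\le C\|v\|_\cX .
\end{equation}

\begin{prop}\label{prop:elliptic}
Let $r\le s$.
\begin{enumerate}
\item If $\Sigma_\varpi\cap\WF^r(u)=\emptyset$, then $u$ is $r$-regular at $\varpi$.
\item If $u$ is $r$-regular on slices at each point of $\Sigma_\varpi$, then $u$ is $r$-regular with weight at $\varpi$.
\item If $u$ is $(r-\delta)$-regular at $\varpi$, then $\WF^r(u)\subset\Sigma$ over a neighborhood of $\varpi$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $e\in S(1)$ be supported in $\pi^{-1}(K)$, with $K$ compact, and suppose that $|p|\ge c\la\zeta\ra^2$ on $\supp e$. For small $h$, $p^\sharp$ is elliptic there too. The parametrix construction gives $Q\in\Op S(\la\zeta\ra^{-1})$, with symbol supported in $\supp e$, such that
$$
\Op(e)\nabla_h-QP^\sharp\in h^\infty\Op S(\la\zeta\ra\la\eta\ra^{-N}).
$$
Let $T=1$ near $K$. Then \eqref{eq:F}, \eqref{eq:source} and Lemma~\ref{lemma:mapping}(2) give
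$$
\|\Op(e)\nabla_hu\|\le C\sum_{i,j}\|\kappa_{ij}^\flat T\nabla_hu\|+\cO(h^{s+1}).
$$
Since $\la x/h\ra\le h^{\mu-1}\la x/h^\mu\ra$, \eqref{eq:flat} and \eqref{eq:parameters} imply $|\kappa^\flat|\le Ch^{\delta+1/2}w$. Also $w\le h^{-1/2}$. Hence, both for $W=1$ and for $W=w$,
\begin{equation}\label{eq:elliptic}
\|W\Op(e)\nabla_hu\|\le Ch^\delta\|WT\nabla_hu\|+\cO(h^{s+1/2}).
\end{equation}
Taking $W=1$ and $e$ supported near a point outside $\Sigma$ proves (3).

For (1) take $W=1$, and for (2) take $W=w$. By induction on $r$ in steps of $\delta$, we may assume that $\|WT\nabla_hu\|=\cO(h^{r-\delta})$ for some $T$ equal to $1$ near $\varpi$. Let $T'$ be another such operator, whose symbol has very small support. As $\Sigma_\varpi$ is compact, a partition of unity gives
$$
T'=\Op(e)+\sum_l\Op(b_l).
$$
Here $e$ is as above, the sum is finite, and each $b_l\in\CI_c$ is supported in a neighborhood of a point of $\Sigma_\varpi$ on which the assumed estimate holds. Then $\|W\Op(b_l)\nabla_hu\|=\cO(h^r)$, where in case (2) we use \eqref{eq:wX}. With \eqref{eq:elliptic} this gives $\|WT'\nabla_hu\|=\cO(h^r)$.
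\end{proof}

\section{Propagation estimates}\label{sec:prop-est}
We begin with the main estimate. Regularity on slices refers here to the coordinate $x_1$ in the statement.

\begin{prop}\label{prop:transversal}
Let $q=(z_0,\zeta_0)\in\Sigma\cap T_Y^*X$ satisfy $H_px_1(q)>0$, and let $r\le s$. Suppose that
\begin{enumerate}
\item $\WF^r(u)\cap\{x_1<0\}$ misses a neighborhood of $q$;
\item $u$ is $(r-\delta)$-regular on slices at $q$;
\item $u$ is $(r-\alpha)$-regular with weight at $\pi(q)$.
\end{enumerate}
Then $u$ is $r$-regular on slices at $q$.
\end{prop}

\begin{proof}
Take $\ep$ so small that the hypotheses hold on the balls of radius $10\ep$ about $q$ and $\pi(q)$. Two further smallness conditions appear below. Throughout, $h$ is small depending on $\ep$.

\emph{Step 1: the source.} We claim that if $B'\in\Op S_c(1)$ has symbol supported within $\ep$ of $q$, then
\begin{equation}\label{eq:F-est}
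\|B'F\|_\cY=\cO(h^r).
\end{equation}
The terms of \eqref{eq:F} that contain $f_j$ are $\cO(h^s)$ by \eqref{eq:source} and Lemma~\ref{lemma:mapping}. In the other terms we may, up to $O(h^\infty)$, replace $hD_ju$ by $ThD_ju$, where $T$ is a tangential cutoff supported within $2\ep$ of $\pi(q)$. Split $\kappa^\flat=\kappa^{\rm mid}+\kappa^{\rm hi}$, where $\kappa^{\rm hi}$ contains the dyadic pieces with $2^\nu>\ep/h$.

By \eqref{eq:dyadic}, $|\kappa^{\rm hi}|\le C_\ep h^\alpha\la x/h\ra^{-2}=C_\ep h^{\alpha+1}w^2$. The inequality dual to \eqref{eq:wX} is $\|wv\|_\cY\le C\|v\|$. So hypothesis (3) gives
$$
h^{-1}\|\kappa^{\rm hi}T\nabla_hu\|_\cY\le Ch^\alpha\|wT\nabla_hu\|=\cO(h^r).
$$

The spectrum of $\kappa^{\rm mid}$ lies in $|\xi|\le2\ep/h$. Take $\beta_0,\beta_1\in\CI_c(\RR^k)$ supported within $2\ep$ and $5\ep$ of $\xi_0$, and equal to $1$ near the closed balls of radii $\ep$ and $4\ep$, respectively. Then $B'=B'\beta_0(hD_x)$ modulo $h^\infty\Op S_c(1)$, and
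$$
\beta_0(hD_x)\kappa^{\rm mid}=\beta_0(hD_x)\kappa^{\rm mid}\beta_1(hD_x).
$$
The operator $\beta_1(hD_x)T\nabla_h$ is microsupported within $7\ep$ of $q$, and $\kappa^{\rm mid}$ satisfies \eqref{eq:flat}. So hypothesis (2) and \eqref{eq:parameters} give
$$
h^{-1}\|\kappa^{\rm mid}\beta_1(hD_x)T\nabla_hu\|_\cY\le Ch^{\mu\alpha+\mu-1}\|\beta_1(hD_x)T\nabla_hu\|_\cX=\cO(h^r).
$$
This proves \eqref{eq:F-est}.

\emph{Step 2: the commutator.} Use \eqref{eq:commutant} with
$$
\phi_0=\int_0^{x_1}\rho .
$$
For $|x_1|\le 1$ we have $|\phi_0|\le C|x_1|^\theta$, uniformly in $h$. Therefore $a$ has a positive lower bound on a neighborhood of $q$, both independent of $h$. For the same reason $K_\ep$ lies in a fixed compact subset of $\{\omega\le\ep^2,\ x_1<0\}$. Moreover $a\in S_c(1)$ and $\pa_za\in S_c(\rho)$.

On $\{\omega\le\ep^2\}$ we have $|H_{p^\sharp}\omega|\le C\ep\rho$, with $C$ independent of $\ep$ and $h$. So for small $\ep$,
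$$
H_{p^\sharp}\phi=\rho\,\pa_{\xi_1}p^\sharp+H_{p^\sharp}\omega\ge c\rho
$$
there. By \eqref{eq:da}, $H_{p^\sharp}a=-b^2+e$. Here
$$
b=b_0(H_{p^\sharp}\phi)^{1/2}\in S_c(\rho^{1/2}),
$$
and $e\in S_c(1)$ is supported in $K_\ep$. Let $A,B,E$ be the quantizations of $a,b,e$. Lemma~\ref{lemma:commutator} gives
\begin{equation}\label{eq:comm}
\tfrac ih[P^\sharp,A]=-B^2+E+h^{1-\mu}R,
\end{equation}
where $R\in\Op S_c(\rho)$ is microsupported in $\supp\psi$.

For fixed $h$ these operators map $u$ to Schwartz functions, so we can apply \eqref{eq:comm} to $u$ and pair with $u$. By (1), $|\la Eu,u\ra|^{1/2}=\cO(h^r)$. By (2) and Lemma~\ref{lemma:mapping}(1), $|\la Ru,u\ra|^{1/2}=\cO(h^{r-\delta})$. The left side is at most $2|\la F,Au\ra|$ in absolute value. Using \eqref{eq:F-est} and $2\delta\le1-\mu$, we obtain
\begin{equation}\label{eq:B-est}
\|Bu\|^2\le\cO(h^r)\|Au\|_\cX+\cO(h^r)^2 .
\end{equation}

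\emph{Step 3: the flux through a slice.} Let $v=Au$, and put
$$
J(x_1)=\re\int\sum_j\kappa^\sharp_{1j}(hD_jv)\,\bar v\,dz'.
$$
Since $\kappa^\sharp$ is real and symmetric,
$$
\im(P^\sharp v\cdot\bar v)=-h\sum_{i,j}\pa_i\re\big(\kappa^\sharp_{ij}(hD_jv)\bar v\big).
$$
Hence $\sup|J|\le h^{-1}\|P^\sharp v\|_\cY\|v\|_\cX$.

Let $c_0=\sum_j\kappa_{1j}(z_0)\zeta_{0,j}=\frac12H_px_1(q)>0$. Up to $O(h^\infty)$, $v$ is unchanged by a cutoff to $|z-z_0|\le2\ep$. It is also unchanged by $\beta((hD-\zeta_0)/\ep)$, where $\beta\in\CI_c$ equals $1$ near the unit ball. The operator $(hD_j-\zeta_{0,j})\beta((hD-\zeta_0)/\ep)$ is convolution with a function of $L^1$ norm $C\ep$. As $\kappa$ is continuous and $\kappa^\sharp\to\kappa$ uniformly, for small $\ep$ we get
$$
\Big\|\sum_j\kappa^\sharp_{1j}hD_jv-c_0v\Big\|_\cX\le\frac{c_0}2\|v\|_\cX+O(h^\infty).
$$
Insert this in $J$ and take the supremum over $x_1$. The result is
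$$
\|v\|_\cX\le Ch^{-1}\|P^\sharp v\|_\cY+O(h^\infty).
$$

By \eqref{eq:comm}, $h^{-1}P^\sharp v=AF+i(B^2-E-h^{1-\mu}R)u$. Since $B$ is bounded from $L^2$ to $\cY$, we find
$$
\|Au\|_\cX\le C\|Bu\|+\cO(h^r).
$$
With \eqref{eq:B-est} this gives $\|Au\|_\cX=\cO(h^r)$. Near $q$, $A$ has a parametrix in $\Op S_c(1)$. This parametrix is bounded on $\cX$, and the proposition follows.
\end{proof}

A glancing point is the only point of $\Sigma$ in its fiber of $\pi$. The background regularity there is thus supplied by the previous step of the induction, as was observed in \cite{GW}. In the case $\alpha\le1$ below we use the quadratic form in the manner of \cite{Vasy}.

\begin{prop}\label{prop:glancing}
Let $q=(z_0,\zeta_0)\in\cG$ and $r\le s$. Let $\phi_0$ be a real $\CI$ function near $q$, independent of $\xi$ if $\alpha\le1$, with $\phi_0(q)=0$ and $H_p\phi_0(q)\ne0$. If $\phi_0\ge0$ on $\WF^r(u)\cap\Sigma$ near $q$, then $q\notin\WF^r(u)$.
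\end{prop}

\begin{proof}
Choose the sign of $P$ so that $H_p\phi_0(q)>0$. The hypothesis persists when $r$ is lowered, so by induction we may assume $q\notin\WF^{r-\delta}(u)$. Let $\varpi=\pi(q)$. Since $\Sigma_\varpi=\{q\}$, Proposition~\ref{prop:elliptic}(1) gives a tangential $T$, equal to $1$ near $\varpi$, with
\begin{equation}\label{eq:background}
\|T\nabla_hu\|=\cO(h^{r-\delta}).
\end{equation}
All symbols below are supported where $T=1$.

\emph{The case $\alpha>1$.} Use \eqref{eq:commutant} with $\ep$ small. By Proposition~\ref{prop:elliptic}(3), $K_\ep$ misses $\WF^r(u)$. Since $\kappa^\sharp\to\kappa$ in $C^1$, we have $H_{p^\sharp}\phi\ge c>0$ on $\supp\psi$. So \eqref{eq:comm} holds with $1$ in place of $\rho$. For $B'$ as in \eqref{eq:F-est}, it follows from \eqref{eq:F}, \eqref{eq:flat} and \eqref{eq:parameters} that
$$
\|B'F\|\le\cO(h^s)+Ch^{\mu\alpha-1}\|T\nabla_hu\|=\cO(h^r).
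$$
Pairing as before gives $\|Bu\|^2\le\cO(h^r)\|Au\|+\cO(h^r)^2$. By \eqref{eq:da}, $a$ is the product of $b$ and an element of $S_c(1)$, so $\|Au\|\le C\|Bu\|+\cO(h^r)$. Hence $\|Bu\|=\cO(h^r)$, and $B$ is elliptic at $q$.

\emph{The case $\alpha\le1$.} Use \eqref{eq:commutant} in the variables $(x,y,\eta)$, centered at $\varpi$. Then $A=\Op(a)$ and $B_0=\Op(b_0)$ are tangential. For small $\ep$, the points of $\Sigma$ over $K_\ep$ are close to $q$, so they lie outside $\WF^r(u)$. By Proposition~\ref{prop:elliptic}(1), $u$ is $r$-regular at each point of $K_\ep$.

We use the ordinary semiclassical calculus in $y$, with symbols depending continuously on the parameter $x$. It contains multiplication by $\kappa_{ij}$. Let $\cE(v,v')=\sum\la\kappa_{ij}hD_jv,hD_iv'\ra$. Then
\begin{equation}\label{eq:form-comm}
\begin{aligned}
\tfrac ih\big(\cE(Au,u)-\cE(u,Au)\big)
={}&\sum\la\tfrac ih[\kappa_{ij},A]hD_ju,hD_iu\ra\\
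&+2\re\sum\la\kappa_{ij}\Op(\pa_{z_j}a)u,hD_iu\ra .
\end{aligned}
\end{equation}
The pairings make sense because $u\in H^{1,-N}$ and $A$ is smoothing in $y$.

Put $v=B_0u$ and insert \eqref{eq:da}. The terms supported in $K_\ep$ are bounded by $\cO(h^r)^2$. Each remainder of the calculus is bounded by $Ch\|T\nabla_hu\|^2+O(h^\infty)$, hence also by $\cO(h^r)^2$. Up to such errors, the right side of \eqref{eq:form-comm} equals $-\cQ$, where
$$
\cQ=-\sum\la\Op(\pa_y\kappa_{ij}\cdot\pa_\eta\phi)hD_jv,hD_iv\ra+2\re\sum\la\Op(\kappa_{ij}\pa_{z_j}\phi)v,hD_iv\ra
$$
and $\phi$ has been cut off outside a neighborhood of $\supp\psi$. By \eqref{eq:source}, the left side of \eqref{eq:form-comm} is bounded by $\cO(h^s)\|\nabla_hAu\|+O(h^\infty)$. Since $a=\phi^2b_0^2$, we have $\|\nabla_hAu\|\le C\|\nabla_hv\|+\cO(h^r)$. Thus
\begin{equation}\label{eq:Q-upper}
|\cQ|\le\cO(h^r)\|\nabla_hv\|+\cO(h^r)^2 .
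\end{equation}

We now bound $\cQ$ from below. Let $o(1)$ denote a number that is as small as we like if first $\ep$ and then $h$ is small. Since $v$ is tangentially microsupported within $\ep$ of $\varpi$, a symbol acting on $\nabla_hv$ can be replaced by its value at $\varpi$, with error $o(1)\|\nabla_hv\|+O(h^\infty)$. Likewise, with $\tilde D=hD-\zeta_0$, we have $\|\tilde D_yv\|\le o(1)\|v\|+O(h^\infty)$.

Moving $B_0$ across the form gives $|\cE(v,v)|\le|\cE(u,B_0^2u)|+\cO(h^r)^2$. By \eqref{eq:source} and \eqref{eq:background}, this is bounded by $\cO(h^r)^2$. On the other hand,
$$
\cE(v,v)=\sum\la\kappa_{ij}\tilde D_jv,\tilde D_iv\ra+\re\sum\la\pa_{\zeta_i}p(z,\zeta_0)v,\tilde D_iv\ra+\la p(z,\zeta_0)v,v\ra .
$$
Both $p$ and $\pa_\xi p$ vanish at $q$, and $p(z,\xi,0)$ is definite. It follows that
$$
\|\tilde Dv\|\le o(1)\|v\|+\cO(h^r).
$$
We may therefore replace $hD$ by $\zeta_0$ in $\cQ$, and obtain
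$$
\cQ\ge\big(H_p\phi_0(q)-o(1)\big)\|v\|^2-\cO(h^r)^2 .
$$
With \eqref{eq:Q-upper} this gives $\|B_0u\|=\cO(h^r)$, and $B_0$ is elliptic at $q$.
\end{proof}

\section{Propagation of singularities}\label{sec:prop-sing}
Let $r\le s$. Over $X\setminus Y$ the set $\WF^r(u)$ lies in $\Sigma$ and is invariant under the flow of $H_p$, by elliptic regularity and H\"ormander's theorem \cite{Hor71}. In particular, an incoming or outgoing ray either misses $\WF^r(u)$ or is contained in it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lemma:reduction}, and let $\varpi=\pi(q_0)$. For each $q\in\Sigma_\varpi$ choose $x_1$ among the $\pm x_j$ so that $H_px_1(q)>0$.

We claim that if $\WF^r(u)$ misses the incoming ray at $q$, then hypothesis (1) of Proposition~\ref{prop:transversal} holds. Otherwise there are $q_l\in\WF^r(u)\cap\{x_1<0\}$ with $q_l\to q$. For a fixed time, the backward bicharacteristics from the $q_l$ stay in $\{x_1<0\}$, and hence in $\WF^r(u)$. By Lemma~\ref{lemma:bichar} they converge to the backward bicharacteristic from $q$. As $\WF^r(u)$ is closed, this is a contradiction.

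Now let $r\le s-\alpha$, and suppose that $u$ is $(r-\delta)$-regular on slices at every point of $\Sigma_\varpi$. By Proposition~\ref{prop:elliptic}(2) and $\delta<\alpha$, $u$ is $(r-\alpha)$-regular with weight at $\varpi$. By Proposition~\ref{prop:transversal}, $u$ is then $r$-regular on slices at every point of $\Sigma_\varpi$. Starting from a very negative $r$, we reach $r=s-\alpha$ in finitely many steps. So $u$ is $(s-\alpha)$-regular with weight at $\varpi$.

At $q_0$, hypotheses (1) and (3) of Proposition~\ref{prop:transversal} now hold for all $r\le s$. A second induction shows that $u$ is $s$-regular on slices at $q_0$. Thus $\WF^s(u)$ misses a neighborhood of $q_0$, and therefore the outgoing ray.
\end{proof}

To pass from Proposition~\ref{prop:glancing} to curves, we combine Bony's argument with the distance function \cite{Bony69} and an approximation scheme like those of \cite{MS,Lebeau}.

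\begin{proof}[Proof of Theorem~\ref{thm:global}]
(1) Let $q\in\WF^s(u)\cap\cG$. Since $u$ has locally finite order, there is $r\le s$ with $q\in\WF^r(u)\setminus\WF^{r-\alpha}(u)$. We construct a forward bicharacteristic from $q$ in $\WF^r(u)\subset\WF^s(u)$. The backward half is obtained by changing the sign of $P$.

Let $\Pi$ be the identity if $\alpha>1$, and $\Pi=\pi$ if $\alpha\le1$. In both cases $V=H_p\Pi$ is continuous. Let $Z$ be the part of $\WF^r(u)\cap\Sigma$ that $\Pi$ maps into a small closed ball about $\Pi q$. The map $\pi|_\Sigma$ is proper, so $Z$ is compact, and
\begin{equation}\label{eq:proper}
q_l\in\Sigma,\quad q'\in\cG,\quad\pi q_l\to\pi q'\quad\Longrightarrow\quad q_l\to q'.
\end{equation}
Hence, if the ball is small, no point related to a point of $Z$ lies in $\WF^{r-\alpha}(u)$. Apply Theorem~\ref{thm:main} to $\pm P$. It shows that the bicharacteristic through a point of $Z\setminus\cG$ stays in $Z$, in both directions, until it reaches $\cG$ or leaves the ball. Combining this with Proposition~\ref{prop:glancing}, we get the following property.

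\smallskip
$(*)$ If $\phi_0$ is smooth and $\phi_0\circ\Pi|_Z$ has a minimum at a point $q''$ over the interior of the ball, then $d\phi_0(V(q''))=0$.
\smallskip

Let $q'\in Z\cap\cG$ lie over the concentric ball of half the radius. For small $t\geq0$, let $d(t)$ be the distance from $\Pi q'+tV(q')$ to $\Pi Z$, and let $\Pi q''$, with $q''\in Z$, be a nearest point. Then $|\Pi q''-\Pi q'|\le Ct$. By $(*)$, the vector $\nu=\Pi q'+tV(q')-\Pi q''$ is orthogonal to $V(q'')$. So wherever the Lipschitz function $d$ is positive and differentiable,
$$
d'(t)\le\frac{\nu}{|\nu|}\cdot V(q')\le|V(q')-V(q'')| .
$$
By \eqref{eq:proper} and compactness, $d(t)=o(t)$ uniformly in $q'$.

Fix a small $t_0>0$. For small $\tau>0$ define $\gamma_\tau:[0,t_0]\to Z$, starting at $q$, by two rules. At a glancing point $q'$, wait for time $\tau$ and then jump to a point of $Z$ whose image is nearest to $\Pi q'+\tau V(q')$. At any other point, follow the bicharacteristic until it reaches $\cG$. The second rule makes sense because the image of the bicharacteristic under $\Pi$ is Lipschitz, so it has a limit at any finite endpoint. If this limit is in $\Pi\cG$, the curve converges to a glancing point by \eqref{eq:proper}. If not, the curve continues by Lemma~\ref{lemma:bichar}.

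There are at most $1+t_0/\tau$ waiting periods. Hence, as $\tau\to0$,
\begin{equation}\label{eq:approx}
\Pi\gamma_\tau(t)=\Pi q+\int_0^tV(\gamma_\tau(t'))\,dt'+o(1)
\end{equation}
uniformly in $t$. In particular $\gamma_\tau$ stays over the smaller ball if $t_0$ is small.

Along a sequence $\tau\to0$, $\Pi\gamma_\tau$ converges uniformly to a Lipschitz curve $c$. If $c(t)\in\Pi\cG$, then $\gamma_\tau(t)$ converges by \eqref{eq:proper}. On a compact interval where $c\notin\Pi\cG$, the $\gamma_\tau$ are eventually bicharacteristics in a fixed compact subset of $\Sigma\setminus\cG$. By Lemma~\ref{lemma:bichar} and a diagonal argument, a subsequence converges to a bicharacteristic on every such interval.

We obtain a pointwise limit $\gamma:[0,t_0]\to Z$ with $\Pi\gamma=c$. By \eqref{eq:proper} it is continuous at the glancing times as well. Dominated convergence in \eqref{eq:approx} gives $(\Pi\gamma)'=V(\gamma)$ everywhere. So $\gamma$ is a bicharacteristic.

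(2) Every point of $\WF^s(u)\cap\Sigma$ is an interior point of a bicharacteristic in that set. At glancing points this is (1). At transversal points it is Theorem~\ref{thm:main} for $\pm P$, and off $Y$ it is H\"ormander's theorem. The set is closed, and bicharacteristics can be concatenated. Thus a bicharacteristic that is maximal within the set, as provided by Zorn's lemma, has no extension in $\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multiple}]
Let $\gamma_0$ be maximal among the backward bicharacteristics from $q$ in $\WF^s(u)$. If it is not maximally extended in $\Sigma$, it ends at a point $q'\in\WF^s(u)$. By Theorem~\ref{thm:global}(1) and H\"ormander's theorem, $q'$ is transversal and its incoming ray misses $\WF^s(u)$. By Theorem~\ref{thm:main}, the incoming ray at some related point $q''$ lies in $\WF^{s-\alpha}(u)$, and necessarily $q''\ne q'$. Repeat the construction with $q''$ and $s-\alpha$. The last assertion holds because, over a compact set, $\WF^r(u)$ is empty for sufficiently negative $r$.
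\end{proof}

\section{Sharpness}\label{sec:sharp}
We place the singularity of the metric in a cone that the incident wave enters only after time $0$, and that the reflected wave has left by then. The first Born approximation can then be justified by the energy inequality alone.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $V_0(x)=|x|^\alpha\varphi(x/|x|)$, where $0\le\varphi\in\CI(\mathbb S^{k-1})$ is nonzero and supported in $\{\vartheta_1\ge1/2\}$. Let $V=\chi V_0$, where $\chi\in\CI_c(\RR^k;[0,1])$ equals $1$ near $0$. Then $V\in I^{[-k-\alpha]}(Y)$. With $y=(t,y')$, take
$$
g=(1+V)^{1/(n-2)}\big((1+V)^{-1}dt^2-dx^2-dy'^2\big).
$$
We use functions independent of $y'$, and suppress that variable. The wave equation then reads
$$
Lu=(1+V)\pa_t^2u-\Delta_xu=0 .
$$
Its energy form is $\cB_t(u,v)=\int\big((1+V)\pa_tu\,\pa_t\bar v+\nabla_xu\cdot\nabla_x\bar v\big)\,dx$.

\emph{Wave packets.} Let $0\le a_\pm\in\CI_c(\RR^k)$ be supported close to $\pm e_1$, with $a_\pm(\pm e_1)>0$. Put
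$$
U_\pm=\int e^{i(t|\xi|-x\cdot\xi)}a_\pm(\xi)\,d\xi,\qquad u^h_\pm=h^{1-k/2}U_\pm(t/h,x/h),
$$
and let $f^h_\pm=Lu^h_\pm=V\pa_t^2u^h_\pm$. The energies of the $u_\pm^h$ are bounded.

If $x\in\supp V_0$, $\xi\in\supp a_\pm$ and $\pm t\le0$, then $|x-t\xi/|\xi||\ge(|x|+|t|)/2$. So $U_\pm$ and its derivatives decrease rapidly in $(t,x)$ on this set. They also do so for $|x|\ge2|t|$. Using Plancherel's theorem in the remaining region, we get for all $l$ and $N$
\begin{equation}\label{eq:packet}
\|\pa_t^lf^h_\pm(t)\|\le Ch^{\alpha-1-l}
\begin{cases}\la t/h\ra^{-N},&\pm t\le0,\\ \la t/h\ra^\alpha,&\pm t\ge0.\end{cases}
\end{equation}

Solve $Lv^h=-f^h_+$ from $t=-\infty$ by Duhamel's formula. Then $u^h=u^h_++v^h$ solves $Lu^h=0$ and has bounded energy. By \eqref{eq:packet}, the energy norm of $\pa_t^lv^h$ at time $t$ is at most
\begin{equation}\label{eq:v-est}
Ch^{\alpha-l}\la t/h\ra^{-N}\ \text{ for }t\le0,\qquad Ch^{\alpha-l}\la t/h\ra^{\alpha+1}\ \text{ for }t\ge0.
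\end{equation}

\emph{The reflected amplitude.} We have
$$
\frac d{dt}\cB_t(v^h,u^h_-)=-\la f^h_+,\pa_tu^h_-\ra+\la\pa_tv^h,f^h_-\ra .
$$
By \eqref{eq:packet} and \eqref{eq:v-est}, the last term has norm $O(h^{2\alpha})$ in $L^1(dt)$. For $1\le t\le2$ we have $\cB_t(u^h_+,u^h_-)=O(h^\infty)$, since the spectra are disjoint and $V\pa_tu_-^h=O(h^\infty)$. Rescaling the remaining term gives
\begin{equation}\label{eq:Born}
\cB_t(u^h,u^h_-)=-C_*h^\alpha+O(h^{2\alpha}),\qquad1\le t\le2,
\end{equation}
where
\begin{align*}
C_*&=\iint V_0\,\pa_t^2U_+\,\overline{\pa_tU_-}\,dx\,dt\\
&=2\pi i\iint|\xi|^3\,\delta_0(|\xi|-|\xi'|)\,\hat V_0(\xi-\xi')\,a_+(\xi)a_-(\xi')\,d\xi\,d\xi'.
\end{align*}
Here $\delta_0$ is the Dirac measure. The first integrand decreases rapidly, and the second formula follows on inserting $e^{-\ep|x|}$ and letting $\ep\to0$. For $\nu$ near $2e_1$, polar coordinates give
$$
\hat V_0(\nu)=\Gamma(k+\alpha)e^{-i\pi(k+\alpha)/2}\int_{\mathbb S^{k-1}}\varphi(\vartheta)(\vartheta\cdot\nu)^{-k-\alpha}\,d\vartheta .
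$$
This is nonzero and has constant argument. So $C_*\ne0$.

\emph{Summation.} Take $\beta\in\CI_c((1,2))$ with integral $1$. For $u$ of bounded energy put $\ell_h(u)=\int\beta(t)\cB_t(u,u^h_-)\,dt$. The family $\beta\,\nabla_{t,x}u^h_-$ is bounded in $L^2$ and is semiclassically microlocalized on the compact set
$$
\Lambda=\{(t,t\xi/|\xi|;\,|\xi|,-\xi):\ 1\le t\le2,\ \xi\in\supp a_-\}.
$$
Therefore
\begin{equation}\label{eq:test}
\WF^\sigma(u)\cap\Lambda=\emptyset\quad\Longrightarrow\quad\ell_h(u)=O(h^{\sigma-1}).
\end{equation}
For fixed $h'$, all $t$-derivatives of $u^{h'}$ have finite energy, and $D_t$ is elliptic on $\Sigma$. So $\ell_h(u^{h'})=O(h^\infty)$ as $h\to0$.

Suppose first that $r>1$, and put
$$
u=\sum_{j\ge1}j^{-1}h_j^{r-1}u^{h_j}.
$$
In $\ell_{h_j}(u)$, the terms of index less than $j$ contribute $O(h_j^\infty)$, with constants depending on $h_1,\dots,h_{j-1}$. Those of index greater than $j$ contribute $O(\sum_{i>j}h_i^{r-1})$. So if the $h_j$ are chosen successively small enough, \eqref{eq:Born} gives
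$$
|\ell_{h_j}(u)|\ge\tfrac12|C_*|\,j^{-1}h_j^{r+\alpha-1}.
$$
By \eqref{eq:test}, $\WF^\sigma(u)$ meets $\Lambda$ for every $\sigma>r+\alpha$. These intersections are nested compact sets, so they have a common point. The straight ray through it issues from a transversal point $q_0=(0,0;|\xi|,-\xi)$ with $\xi\in\supp a_-$. For $t>0$ this ray stays in $\{x_1<0\}$, where $V=0$. Hence the outgoing ray at $q_0$ lies in $\WF^\sigma(u)$ for all $\sigma>r+\alpha$.

It remains to examine the incoming rays. By \eqref{eq:v-est}, all $t$-derivatives of $\sum j^{-1}h_j^{r-1}v^{h_j}$ are in $L^2_\loc$ for $t<0$. This sum therefore has no wave front set on $\Sigma\cap\{t<0\}$. The sum $\sum j^{-1}h_j^{r-1}u_+^{h_j}$ lies in $H^r_\loc$, because its terms have disjoint spectra and $\sum j^{-2}<\infty$. Its spectrum lies in the cone generated by the covectors $(|\xi|,-\xi)$ with $\xi\in\supp a_+$. Thus $\WF^r(u)$ misses the incoming rays at all points related to $q_0$, and $\WF(u)$ misses the incoming ray at $q_0$.

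For $r\le1$, carry out the construction for $r+l>1$, with $l$ an integer, and apply $D_t^l$. The result is a solution in $H^{1,-l}_\loc$, and its Sobolev orders on $\Sigma$ are lower by exactly $l$.
\end{proof}

\end{document}
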